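\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\def\Ex{{\mathbb E}}
\def\Pr{{\mathbb P}}
\def\er{{\mathbb R}}
\def\ve{\varepsilon}
\def\de{\mathrm{d}}
\def\conv{\mathrm{conv}}
\def\law{{\cal L}}
\def\cals{{\cal S}}
\def\calm{{\cal M}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Sudakov minoration for log-concave vectors\\ up to an iterated logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be an arbitrary log-concave random vector. We show that if a family of at least $\exp(p\log\log p)$
linear forms in $X$ is $A$-separated in $L_p$, then its expected range is at least a universal multiple
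of $A$. This proves the Sudakov minoration conjecture of Lata{\l}a and of Mendelson, Milman and Paouris up to
a factor $\log\log p$, and up to a factor $\log\log d$ in dimension $d$. The proof is based on displacement convexity
of entropy and on estimates of mutual information.
\end{abstract}

\section{Introduction and statement of the result}

Let $X$ be a random vector in $\er^d$ and let $T\subset\er^d$. If $|T|\leq e^p$, then replacing a maximum by a sum shows that
$\Ex\sup_{t,s\in T}\langle t-s,X\rangle$ is at most $e^2\sup_{t,s\in T}\|\langle t-s,X\rangle\|_p$, where
$\|\xi\|_p=(\Ex|\xi|^p)^{1/p}$. A Sudakov-type minoration is a converse of this estimate for large separated sets.
The following terminology comes from \cite{La}.

\begin{dfn}
A vector $X$ satisfies $\mathrm{SMP}_p(\kappa)$ if, whenever $|T|\geq e^p$ and
\begin{equation}
\label{sep}
\|\langle t-s,X\rangle\|_p\geq A\quad\mbox{for all distinct }t,s\in T,
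\end{equation}
one has $\Ex\sup_{t,s\in T}\langle t-s,X\rangle\geq\kappa A$. It satisfies $\mathrm{SMP}(\kappa)$ if this holds for
every $p\geq1$.
\end{dfn}

This property holds with a universal $\kappa$ for Gaussian vectors \cite{Su}, for independent signs \cite{Ta1} and for vectors with
independent symmetric log-concave coordinates \cite{Ta2,La97}. Lata{\l}a \cite{La} and, independently,
Mendelson, Milman and Paouris \cite{MMP} conjectured that log-concavity alone is sufficient.

\begin{conj}
\label{conj}
There is $\kappa>0$ such that all log-concave vectors, in all dimensions, satisfy $\mathrm{SMP}(\kappa)$.
\end{conj}

The conjecture is known under additional structural assumptions. It holds for densities that depend only on an $l_r$-norm \cite{La} and
for certain products of such densities \cite{Be}. Bednorz, Martynek and Meller proved it for unconditional vectors with negatively associated
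magnitudes \cite{BMM1} and have announced a proof for all unconditional vectors \cite{BMM2}.

Much less is known for general log-concave vectors. It was shown in \cite{La} that they satisfy $\mathrm{SMP}_p(1/(Cp))$ and
$\mathrm{SMP}(1/(Cd))$, and that \eqref{sep} gives the conjectured lower bound if $|T|\geq e^{e^p}$ or if $p\geq 2d\log(d+e)$. Comparison
with a Gaussian vector (see \cite{Bi}) gives a constant of order $(p\log d)^{-1/2}$. All bounds known to us lose a power of $p$ in general.

We replace $e^{e^p}$ by $e^{p\log\log p}$. Put
\[
L(p):=\log\log(p+e^e).
\]

\begin{thm}
\label{main}
Let $X$ be a log-concave vector in $\er^d$ and $p\geq1$. If $T\subset\er^d$ satisfies \eqref{sep} and $|T|\geq e^{pL(p)}$, then
\[
\Ex\sup_{t,s\in T}\langle t-s,X\rangle\geq\frac1CA.
\]
\end{thm}

As a consequence every log-concave vector satisfies $\mathrm{SMP}_p(1/(CL(p)))$ and $\mathrm{SMP}(1/(CL(d)))$. We do not know how to remove
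the factor $L(p)$, so Conjecture \ref{conj} itself remains open. Remark \ref{loss} locates the loss.

The closest earlier work, in method, is Zhang's proof \cite{Zh} of the comparison of weak and strong moments. He interpolates
conditional laws, resamples a label, and compares the correlations that can be reached with a given amount of mutual information.
Lemma \ref{zhang} is a variant of his inequality, and Lemma \ref{descent} uses the same resampling device.

Two obstacles separate this technique from a minoration. First, an $L_p$-distance is certified by the barycenter of a measure of relative entropy
about $p$, and this measure may fluctuate strongly around its barycenter. Second, bounds on mutual information only place a point of $T$ close to
an average of many other points, not close to a point of a small net. This is the difference between packing and the convexified packing of \cite{AMST},
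and for general convex bodies it cannot be ignored, since duality of entropy fails \cite{OA}. We deal with both obstacles by choosing a probability
measure on $T$ for which \emph{averages of averages} have a small expected supremum.

Section 2 contains the tools from information theory. The measure on $T$ is constructed in Section 3. In Section 4 we control the fluctuations
mentioned above. Theorem \ref{main} is proved in Section 5, and its consequences are derived in Section 6.

\medskip

\noindent
{\bf Notation.} We write $h_T(x)=\sup_{t\in T}\langle t,x\rangle$, $\law(X)$ for the law of $X$, and $\bar\nu$ for the barycenter of a probability
measure $\nu$. Relative entropy is denoted by $D(\nu\|\mu)$ and mutual information by $I(X;Y)$. If $X\sim\nu$ and $Y$ is another random variable, then
$\nu^Y$ is the conditional law of $X$ given $Y$. Variables on which we condition in this notation take finitely many values.
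The letter $C$ stands for a universal constant that may change from line to line, while $C_1,C_2$ and $p_0$ are fixed universal constants.

\section{Basic facts}

We first recall the one-dimensional estimates that we need.

\begin{lem}
\label{onedim}
Let $\xi$ be a symmetric log-concave random variable and $p\geq q\geq2$. Then $\|\xi\|_2\leq\sqrt2\|\xi\|_1$,
$\|\xi\|_p\leq\frac pq\|\xi\|_q$ and $\Pr(\xi\geq\frac12\|\xi\|_p)\geq e^{-3p}$.
\end{lem}

\begin{proof}
The moment bounds are \cite[Lemma 2.3]{La}. By symmetry and the Paley--Zygmund inequality applied to $|\xi|^p$, the probability in question is at least
$\frac184^{-p}\geq e^{-3p}$.
\end{proof}

\begin{rem}
\label{symm}
As in \cite[Lemma 2.1]{La}, it suffices to prove minorations for symmetric vectors. Indeed, assume \eqref{sep}. If
$\langle t-s,\Ex X\rangle\geq A/2$ for some $t,s\in T$, Jensen's inequality gives the lower bound $A/2$. Otherwise \eqref{sep} holds with $A/2$ for
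$X-X'$, where $X'$ is an independent copy of $X$, and passing to $X-X'$ at most doubles the expected supremum.
For symmetric log-concave $X$ and $|T|\geq2$, Lemma \ref{onedim} gives the lower bound $A/(Cp)$. So bounded values of $p$ cause no difficulty.
\end{rem}

We use freely the data processing inequality, convexity of relative entropy, Pinsker's inequality, the inequality
$\int f\de\nu\leq D(\nu\|\mu)+\log\int e^f\de\mu$, and the chain rule
\begin{equation}
\label{chain}
\Ex D(\nu^Y\|\mu)=I(X;Y)+D(\nu\|\mu),\qquad X\sim\nu.
\end{equation}
For a compactly supported probability measure $\mu$ and $q>0$ let
\[
K_q(\mu):=\{\bar\nu\colon\ D(\nu\|\mu)\leq q\}.
\]
This set is convex and compact. For a fixed $p$ we put
\[
|u|_\mu:=\max_{z\in K_p(\mu)}\langle u,z-\bar\mu\rangle .
\]
The functional $|\cdot|_\mu$ is nonnegative and sublinear, and it is even if $\mu$ is symmetric. Mixing $\nu$ with $\mu$ shows that
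\begin{equation}
\label{scale}
\langle u,\bar\nu-\bar\mu\rangle\leq\Big(1+\frac1pD(\nu\|\mu)\Big)|u|_\mu .
\end{equation}

Log-concavity will enter through displacement convexity of entropy. For two measures the next statement may be found in
\cite[Proposition 2.3]{ASZ} and \cite[Lemma 2.1]{Zh}; the general case follows by induction.

\begin{lem}
\label{interp}
Let $\mu$ be a compactly supported log-concave probability measure. Let $\nu_1,\ldots,\nu_k$ have finite entropy relative to $\mu$, and let $a_i\geq0$,
$\sum_ia_i=1$. Then there is a coupling $X_i\sim\nu_i$ such that
\[
D\Big(\law\Big(\sum_ia_iX_i\Big)\Big\|\mu\Big)\leq\sum_ia_iD(\nu_i\|\mu).
\]
\end{lem}

We also need Ky Fan's minimax theorem \cite{Fan} in the following form. Let $E$ be a compact metric space, $F$ a convex set, and let $f(x,y)$ be continuous in
$x\in E$ and concave in $y\in F$. Suppose that for all $x_0,x_1\in E$ and $\theta\in[0,1]$ there is $x\in E$ with
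$f(x,\cdot)\leq(1-\theta)f(x_0,\cdot)+\theta f(x_1,\cdot)$. Then $\min_x\sup_yf=\sup_y\min_xf$.

\medskip

A \emph{test law} is a finitely supported probability measure on $\er^d$. For a test law $\sigma$, a compactly supported probability measure $\nu$ and
$r\in[0,\infty]$ define
\begin{align*}
R_r(\sigma,\nu)&:=\sup\{\Ex\langle b,X-\bar\nu\rangle\colon\ b\sim\sigma,\ X\sim\nu,\ I(b;X)\leq r\},\\
W(\sigma,\nu)&:=R_\infty(\sigma,\nu),\\
\cals_r(\sigma)&:=\{\law(\Ex(b|Y))\colon\ b\sim\sigma,\ Y\mbox{ takes finitely many values},\ I(b;Y)\leq r\}.
\end{align*}
The quantities $R_r$ are nonnegative and do not change when $\sigma$ or $\nu$ is translated. The supremum defining $W$ is attained. The function $W$ is concave in
$\sigma$, since couplings may be mixed. It is continuous in $\sigma$ on a fixed finite set, and weakly continuous in $\nu$ on a fixed compact set.

\begin{lem}
\label{props}
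i) If $X=\sum_ia_iX_i$ is a finite convex combination, then
$R_r(\sigma,\law(X))\leq\sum_ia_iR_r(\sigma,\law(X_i))$.\\
ii) If $\sigma^{(m)}$ is the law of the mean of $m$ independent vectors with law $\sigma$, then $R_r(\sigma^{(m)},\nu)\leq R_{r/m}(\sigma,\nu)$.\\
iii) The set $\cals_r(\sigma)$ is convex, and $\cals_r(\sigma')\subset\cals_r(\sigma)$ for every $\sigma'\in\cals_\infty(\sigma)$.\\
iv) $R_r(\sigma,\nu)=\sup\{W(\sigma',\nu)\colon\ \sigma'\in\cals_r(\sigma)\}$.
\end{lem}

\begin{proof}
i) Given a coupling $(b,X)$, make $b$ independent of $(X_i)_i$ conditionally on $X$. Then $I(b;X_i)\leq I(b;X)$.

ii) Given a coupling of the mean with $X$, make the summands $b_1,\ldots,b_m$ independent of $X$ conditionally on their mean. As the $b_k$ are independent,
$\sum_kI(b_k;X)\leq I(b_1,\ldots,b_m;X)\leq r$. If $U$ is an independent uniform index, then $I(b_U;X)\leq r/m$, and $b_U$ has the same correlation with $X$ as the mean.

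iii) To mix two laws, choose between the corresponding variables $Y$ with an independent coin, and include the coin in $Y$. For the second claim let
$b'=\Ex(b|Y')\sim\sigma'$. Given a pair $(b',Y)$, make $Y$ independent of $b$ conditionally on $b'$. Then $\Ex(b'|Y)=\Ex(b|Y)$ and $I(b;Y)\leq I(b';Y)$.

iv) If $b'=\Ex(b|Y)$ is coupled with $X$, make $X$ independent of $(b,Y)$ conditionally on $b'$. The correlations of $b$ and $b'$ with $X$ then agree, and
$I(b;X)\leq I(b;Y)$. Conversely, given a coupling $(b,X)$, let $Y$ be the cell containing $X$ in a fine finite partition. Then $I(b;Y)\leq I(b;X)$, and
$\Ex\langle\Ex(b|Y),X\rangle=\Ex\langle b,\Ex(X|Y)\rangle$ tends to $\Ex\langle b,X\rangle$ as the mesh tends to zero.
\end{proof}

In the rest of this section $\mu$ is a compactly supported log-concave probability measure with a density. The next lemma is
\cite[Proposition 2.2]{Zh}, modified so that $\nu_0$ may differ from $\mu$.

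\begin{lem}
\label{zhang}
Let $0<h\leq Q$, $D(\nu_0\|\mu)\leq h/4$ and $D(\nu_1\|\mu)\leq Q$. Then for every test law $\sigma$,
\[
W(\sigma,\nu_1)\leq R_h(\sigma,\nu_1)+\frac{12Q}hW(\sigma,\nu_0).
\]
\end{lem}

\begin{proof}
Fix $x\geq h$ and put $\theta:=x/(8x+4Q)$. Take $b\sim\sigma$ and $X_i\sim\nu_i$ with $I(b;X_0)\leq x/2$ and $I(b;X_1)\leq2x$. Conditionally on $b$,
couple $X_0$ and $X_1$ by Lemma \ref{interp}, and let $Z:=(1-\theta)X_0+\theta X_1$. By \eqref{chain},
\[
I(b;Z)\leq(1-\theta)(x/2+h/4)+\theta(2x+Q)\leq x .
\]
Draw $b'$ from the conditional law of $b$ given $Z$, independently of $(X_0,X_1)$ given $Z$. Then $(b',Z)$ has the law of $(b,Z)$, and $I(b';X_i)\leq x$.
Comparing the two expressions for $\Ex\langle b,Z-\Ex Z\rangle$ and optimizing over the initial couplings, we get
\[
(1-\theta)R_{x/2}(\sigma,\nu_0)+\theta R_{2x}(\sigma,\nu_1)\leq(1-\theta)R_x(\sigma,\nu_0)+\theta R_x(\sigma,\nu_1).
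\]
Since $1/\theta\leq12Q/h$, this yields
\[
R_{2x}(\sigma,\nu_1)-R_x(\sigma,\nu_1)\leq\frac{12Q}h\big(R_x(\sigma,\nu_0)-R_{x/2}(\sigma,\nu_0)\big).
\]
Sum over $x=h,2h,4h,\ldots$, and note that $R_x=W$ once $x$ exceeds the Shannon entropy of $\sigma$.
\end{proof}

The last tool is convexity of entropy along generalized geodesics in the sense of \cite{AGS}, here with a discrete base measure.

\begin{lem}
\label{geod}
Let $\sigma$ be a test law, $D(\nu\|\mu)<\infty$ and $\theta\in(0,1)$. There exist $t\sim\sigma$, $X_0\sim\mu$ and $X_1\sim\nu$ such that $(t,X_0)$ attains
$W(\sigma,\mu)$, $(t,X_1)$ attains $W(\sigma,\nu)$, and $Z:=(1-\theta)X_0+\theta X_1$ satisfies $D(\law(Z)\|\mu)\leq\theta D(\nu\|\mu)$.
\end{lem}

\begin{proof}
Take two optimal couplings and join them, conditionally on $t$, by Lemma \ref{interp}. Let $H$ be the Shannon entropy of $\sigma$. Since $I(t;X_i)\leq H$,
\eqref{chain} gives
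\[
I(t;Z)+D(\law(Z)\|\mu)\leq H+\theta D(\nu\|\mu).
\]
It remains to see that $I(t;Z)=H$. Let $u\neq v$ be atoms of $\sigma$. Optimal couplings have monotone support, so $\langle u-v,x-y\rangle\geq0$ whenever $x$ and $y$
lie in the supports of $\law(X_i|t=u)$ and $\law(X_i|t=v)$. The same is then true with $Z$ in place of $X_i$. Thus $\law(Z|t=u)$ and $\law(Z|t=v)$ live in opposite closed
half-spaces. They are absolutely continuous, hence mutually singular. So $t$ is almost surely a function of $Z$.
\end{proof}

\section{A regular measure on the index set}

From now on $P\geq p\geq p_0$, where $p_0$ is sufficiently large. Let $J$ be the least integer with $2^J\geq7\log_2p$, and put
\[
\ell:=2^J,\qquad\beta_j:=\frac{2^{j+2}}p\quad(1\leq j\leq J).
\]
In particular $\log p\leq\ell\leq C\log p$.

\begin{dfn}
A pair $(\mu,T)$ is \emph{admissible} if $\mu$ is a centered, compactly supported log-concave probability measure with a density, $T$ is finite and nonempty,
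$\int h_T\,\de\mu\leq1$, and
\[
|\langle t-s,x-y\rangle|\leq p^3\quad\mbox{for all }t,s\in T\mbox{ and all }x,y\mbox{ in the support of }\mu .
\]
\end{dfn}

Symmetry of $\mu$ is not assumed. If $(\mu,T)$ is admissible, $\sigma$ is a test law on $\conv\,T$ and $\nu\ll\mu$, then
\begin{equation}
\label{pinsker}
W(\sigma,\mu)\leq1\quad\mbox{and}\quad R_r(\sigma,\nu)\leq p^3\sqrt{2r},
\end{equation}
the second bound being a consequence of Pinsker's inequality.

The next lemma is the source of all gains in this paper. Its part iii) says that a vector has small correlation with $X\sim\nu_j$ if it is
an average of $\pi$ of small entropy cost \emph{and} carries little information about $X$.

\begin{lem}
\label{regular}
Let $(\mu,T)$ be admissible and let $\pi_0$ be uniform on $T$. There are a probability measure $\pi$ on $T$ with $D(\pi\|\pi_0)\leq2P$, probability measures
$\nu_1,\ldots,\nu_J$ and functions $B_j$ on $\conv\,T$ with the following properties.\\
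i) If $t\sim\pi$, then for every $Y$,
\[
W(\pi,\mu)-\Ex W(\pi^Y,\mu)\leq\min\{1,I(t;Y)/P\}.
\]
ii) The measure $\nu_j$ is log-concave, $D(\nu_j\|\mu)\leq1/\beta_j$, and
\[
\frac{\de\nu_j}{\de\mu}(x)=a_j\exp\Big(-\frac{h_T(x)-\langle\bar\pi,x\rangle}{\beta_j}\Big)\quad\mbox{for some }a_j\geq1 .
\]
iii) For every probability measure $\pi'$ on $T$ we have $B_j(\bar\pi')\leq2^jD(\pi'\|\pi)/P$. If $X\sim\nu_j$ and $b$ takes finitely many values in $\conv\,T$, then
\[
\Ex\langle b,X-\bar\nu_j\rangle\leq\beta_jI(b;X)+\Ex B_j(b).
\]
\end{lem}

\begin{proof}
For $c\in\conv\,T$ let
\[
\Psi_j(c):=\beta_j\log\int\exp\Big(\frac{\langle c,x\rangle-h_T(x)}{\beta_j}\Big)\de\mu(x).
\]
This function is convex. It is nonpositive because the exponent is, and it is at least $-1$ by Jensen's inequality. Hence
\[
\Phi(\pi):=\sum_{j=1}^J2^{-j}\Psi_j(\bar\pi)-W(\pi,\mu)
\]
is a sum of continuous convex functions of $\pi$, with values in $[-2,0]$. Let $\pi$ maximize $\Phi(\pi)-D(\pi\|\pi_0)/P$. Comparison with $\pi_0$ gives
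$D(\pi\|\pi_0)\leq2P$. Comparison with $\pi^Y$, together with \eqref{chain}, gives
\[
\Ex\Phi(\pi^Y)-\Phi(\pi)\leq I(t;Y)/P .
\]
Each summand of $\Phi$ makes a nonnegative contribution to the left-hand side, so each contribution is at most $I(t;Y)/P$. With \eqref{pinsker} this proves i).

Define $\nu_j$ as in ii), with $a_j=\exp(-\Psi_j(\bar\pi)/\beta_j)$. It is log-concave, and its density is at most $a_j\leq e^{1/\beta_j}$, which proves ii). Put
\begin{align*}
B_j(b)&:=\Psi_j(b)-\Psi_j(\bar\pi)-\langle b-\bar\pi,\bar\nu_j\rangle\\
&\phantom{:}=\beta_j\log\int\exp\Big(\frac{\langle b-\bar\pi,x-\bar\nu_j\rangle}{\beta_j}\Big)\de\nu_j(x)\geq0 .
\end{align*}
For every $\nu'$ we have $\langle b-\bar\pi,\bar\nu'-\bar\nu_j\rangle\leq\beta_jD(\nu'\|\nu_j)+B_j(b)$. Applying this to the conditional law of $X$ given $b$ and averaging,
we obtain the second claim of iii).

For the first claim we may assume $\pi'\ll\pi$. For small $\ve>0$ let $Y\in\{0,1\}$ satisfy $\Pr(Y=1)=\ve$, $\pi^1=\pi'$ and $\pi^0=(\pi-\ve\pi')/(1-\ve)$. Then
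$I(t;Y)=\ve D(\pi'\|\pi)+O(\ve^2)$. The contribution of the $j$-th summand of $\Phi$ equals $2^{-j}\Ex B_j(\Ex(t|Y))\geq2^{-j}\ve B_j(\bar\pi')$.
Divide by $\ve$ and let $\ve\to0$.
\end{proof}

\section{Measures with a prescribed barycenter}

In this section $(\mu,T)$ is admissible and $\pi$ is given by Lemma \ref{regular}. We show that every point of $K_p(\mu)$ is the barycenter of a measure whose
fluctuations are small when tested against laws close to $\pi$.

\begin{prop}
\label{tame}
For every $z\in K_p(\mu)$ there is $\nu$ such that $\bar\nu=z$, $D(\nu\|\mu)\leq20p$ and
\[
W(\sigma,\nu)\leq C\Big(1+\frac{\ell^3}PD(\sigma\|\pi)\Big)\quad\mbox{for all probability measures }\sigma\mbox{ on }T .
\]
\end{prop}

Fix $z\in K_p(\mu)$. For $Q\geq p$ put
\[
\calm(Q):=\{\nu\colon\ \bar\nu=z,\ D(\nu\|\mu)\leq Q\},\qquad\rho_r(\sigma,Q):=\inf_{\nu\in\calm(Q)}R_r(\sigma,\nu).
\]
The set $\calm(Q)$ is nonempty and weakly compact. By Lemma \ref{interp} and Lemma \ref{props} i), the minimax theorem applies to $W(\sigma,\nu)$ with $\nu\in\calm(Q)$ and
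$\sigma$ in any convex set of test laws. Combined with Lemma \ref{props} iii) and iv), it gives
\begin{equation}
\label{flatten}
\rho_r(\sigma,Q)=\sup_{\sigma'\in\cals_r(\sigma)}\rho_\infty(\sigma',Q).
\end{equation}
Thus a constraint on information may be traded for an averaged test law. The next lemma goes in the opposite direction. It introduces such a constraint at the price of a larger $Q$.

\begin{lem}
\label{jump}
Let $0<h\leq p\leq Q$, let $k\geq1$ be an integer, and let $D(\nu_0\|\mu)\leq h/4$. Then for every test law $\sigma$,
\[
\rho_\infty(\sigma,Q+2kh)\leq\rho_{2^{-k}h}(\sigma,Q)+12(k+1)\frac{Q+2kh}hW(\sigma,\nu_0).
\]
\end{lem}

\begin{proof}
We claim that for $Q'\geq p$ and every integer $m\geq1$,
\begin{equation}
\label{onejump}
\rho_{2h/m}(\sigma,Q'+2h)\leq\rho_{h/m}(\sigma,Q')+\frac{12Q'}hW(\sigma,\nu_0).
\end{equation}
Put $r:=2h/m$, and let $X\sim\nu\in\calm(Q')$ and $\ve>0$. We construct $b_1,\ldots,b_m$ one after another. Given $Y_i:=(b_1,\ldots,b_{i-1})$, let $b_i$ have law $\sigma$ and be
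coupled with $X\sim\nu^{Y_i}$ so that the mutual information is at most $r$ and $R_r(\sigma,\nu^{Y_i})$ is attained up to $\ve$. The vectors $b_i$ are then independent, and
$I(X;Y_i)\leq2h$. Since $b_i$ is independent of $Y_i$,
\[
\Ex\langle b_i,X-z\rangle=\Ex\langle b_i,X-\Ex(X|Y_i)\rangle\geq\Ex R_r(\sigma,\nu^{Y_i})-\ve .
\]
Apply Lemma \ref{interp} to the measures $\nu^{y}$ with weights $\Pr(Y_i=y)$. By \eqref{chain} the law $\nu'$ of the resulting convex combination belongs to $\calm(Q'+2h)$.
By Lemma \ref{props} i),
\[
\Ex R_r(\sigma,\nu^{Y_i})\geq R_r(\sigma,\nu')\geq\rho_r(\sigma,Q'+2h).
\]
Averaging over $i$ and letting $\ve\to0$ we get $W(\sigma^{(m)},\nu)\geq\rho_r(\sigma,Q'+2h)$. On the other hand, Lemma \ref{zhang} and Lemma \ref{props} ii) give
\[
W(\sigma^{(m)},\nu)\leq R_{h/m}(\sigma,\nu)+\frac{12Q'}hW(\sigma,\nu_0).
\]
Taking the infimum over $\nu$ proves \eqref{onejump}.

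To conclude, use Lemma \ref{zhang} to pass from $\rho_\infty(\sigma,Q+2kh)$ to $\rho_h(\sigma,Q+2kh)$. Then use \eqref{onejump} with $m=2^i$ and $Q'=Q+2(k-i)h$ for $i=1,\ldots,k$.
\end{proof}

We now alternate Lemma \ref{jump} and \eqref{flatten}. After two rounds the test law is an average of averages, and Lemma \ref{regular} makes the errors decay.

\begin{proof}[Proof of Proposition \ref{tame}]
The function $-D(\cdot\|\pi)$ is concave. By the minimax theorem it is therefore enough to show that
\begin{equation}
\label{goal}
\rho_\infty(\sigma_0,20p)\leq C(1+\ell^3x/P)
\end{equation}
for each fixed $\sigma_0$ with $x:=D(\sigma_0\|\pi)<\infty$. For $1\leq j\leq J$ set
\[
h_j:=2^{-j}p,\qquad k_j:=\begin{cases}4j,&j<J,\\ \ell,&j=J,\end{cases}\qquad r_j:=2^{-k_j}h_j .
\]
Then $r_j=2^{-5j}p$ for $j<J$, $r_J\leq p^{-6}$, and $k_j+1\leq3\cdot2^j$. Let $Q_J:=p$ and $Q_{j-1}:=Q_j+2k_jh_j$, so that
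$Q_0\leq3p+8p\sum_{j\geq1}j2^{-j}=19p$. Using \eqref{flatten}, choose successively $\sigma_j\in\cals_{r_j}(\sigma_{j-1})$, $1\leq j<J$, such that
\begin{equation}
\label{choice}
\rho_{r_j}(\sigma_{j-1},Q_j)\leq\rho_\infty(\sigma_j,Q_j)+2^{-j}.
\end{equation}
By Lemma \ref{props} iii), $\sigma_j\in\cals_{r_j}(\sigma_0)$.

Let $3\leq j\leq J$. Then $\sigma_{j-2}$ is the law of the barycenter $b$ of $\sigma_0^Y$, for some $Y$ with $\Ex D(\sigma_0^Y\|\pi)\leq r_{j-2}+x$; here we used \eqref{chain}.
Lemma \ref{props} iv) and Lemma \ref{regular} iii) yield
\begin{align*}
W(\sigma_{j-1},\nu_j)&\leq R_{r_{j-1}}(\sigma_{j-2},\nu_j)\leq\beta_jr_{j-1}+\Ex B_j(b)\\
&\leq\beta_jr_{j-1}+\frac{2^j(r_{j-2}+x)}P\leq2^{11-4j}+\frac{2^jx}P=:\ve_j .
\end{align*}
Moreover $D(\nu_j\|\mu)\leq1/\beta_j=h_j/4$. For $j=1,2$ we have instead $W(\sigma_{j-1},\mu)\leq1\leq\ve_j$. So Lemma \ref{jump}, with $\nu_0=\nu_j$ or $\nu_0=\mu$, shows that for all $j\leq J$,
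\[
\rho_\infty(\sigma_{j-1},Q_{j-1})\leq\rho_{r_j}(\sigma_{j-1},Q_j)+C4^j\ve_j .
\]
Finally $\rho_{r_J}(\sigma_{J-1},p)\leq p^3\sqrt{2r_J}\leq2$ by \eqref{pinsker}. Adding these estimates to \eqref{choice} we obtain
\[
\rho_\infty(\sigma_0,Q_0)\leq3+C\sum_{j=1}^J\Big(4^{-j}+\frac{8^jx}P\Big),
\]
which implies \eqref{goal}.
\end{proof}

\section{Estimates for general log-concave measures}

We first show that a large part of $T$ is close to $K_{3r}(\pi)$ for $r$ much smaller than $p$. The error is only logarithmic in $p/r$, because of the following lemma.

\begin{lem}
\label{descent}
Let $(\mu,T)$ be admissible and let $\pi$ be given by Lemma \ref{regular}. For $s\in T$ let $\eta_s$ be a probability measure with barycenter $z_s$ and $D(\eta_s\|\mu)\leq Q$. Put
\[
G(a):=\sup\big\{\Ex\big(\langle t,z_s\rangle+W(\pi^s,\eta_s)\big)\colon\ s\sim\pi,\ t\sim\pi,\ I(s;t)\leq a\big\},
\]
where $\pi^s$ is the law of $t$ given $s$. Then for $k\geq1$,
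\[
G(\infty)\leq G(2^{-k}Q)+2+2kQ/P .
\]
\end{lem}

\begin{proof}
Take a coupling $(s,t)$ with $I(s;t)\leq a$, and $\theta\in(0,1)$. Conditionally on $s$, apply Lemma \ref{geod} to $\pi^s$ and $\eta_s$. We get $X_0\sim\mu$, $X_1$ and
$Z=(1-\theta)X_0+\theta X_1$ such that $I(s;Z)\leq\theta Q$ by \eqref{chain}, and
\[
\Ex\langle t,Z\rangle=(1-\theta)\Ex W(\pi^s,\mu)+\theta\,\Ex\big(\langle t,z_s\rangle+W(\pi^s,\eta_s)\big).
\]
Draw $t'$ from the conditional law of $t$ given $Z$, independently of all other variables given $Z$. Then $t'\sim\pi$ and $I(s;t')\leq\theta Q$. Since $X_1$ has law $\eta_s$ given $s$,
\[
\Ex\langle t,Z\rangle=\Ex\langle t',Z\rangle\leq(1-\theta)W(\pi,\mu)+\theta G(\theta Q).
\]
By Lemma \ref{regular} i) it follows that
\[
G(a)\leq G(\theta Q)+\frac1\theta\min\Big\{1,\frac aP\Big\}.
\]
Use this with $a=\infty$, $\theta=1/2$, and then with $a=2^{-i}Q$, $\theta=2^{-i-1}$ for $1\leq i<k$.
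\end{proof}

\begin{prop}
\label{approx}
Let $(\mu,T)$ be admissible, let $\pi$ be given by Lemma \ref{regular}, and let $0<r\leq p/\ell^3$. There are a set $T'\subset T$ with $|T'|\geq e^{-7P}|T|$ and a map
$b\colon T'\to K_{3r}(\pi)$ such that
\[
|s-b(s)|_\mu\leq C\Big(1+\frac pP\log\frac pr\Big)\quad\mbox{for all }s\in T'.
\]
\end{prop}

\begin{proof}
Let $\Gamma$ be the set of couplings $(s,t)$ of $\pi$ with itself such that $I(s;t)\leq r$. It is convex and compact. Choose arbitrary points $z_s\in K_p(\mu)$, $s\in T$, and let $\eta_s$ be the
measures given for them by Proposition \ref{tame}. For every coupling in $\Gamma$,
\[
\Ex W(\pi^s,\eta_s)\leq C(1+\ell^3r/P)\leq C .
\]
The coupling $t=s$ shows that $G(\infty)\geq\Ex\langle s,z_s\rangle$. Thus Lemma \ref{descent} with $Q=20p$ and $k=\lceil\log_2(20p/r)\rceil$ gives
\[
\min_\Gamma\Ex\langle s-t,z_s\rangle\leq\delta:=C\Big(1+\frac pP\log\frac pr\Big).
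\]
The expectation is affine both in the coupling and in $(z_s)_{s\in T}$. By the minimax theorem a single coupling in $\Gamma$ works for all choices of $(z_s)$. For this coupling put
$b(s):=\Ex(t|s)$, the barycenter of $\pi^s$. Then
\[
\Ex|s-b(s)|_\mu\leq\delta\quad\mbox{and}\quad\Ex D(\pi^s\|\pi)\leq r .
\]
Let $T'$ consist of the atoms $s$ of $\pi$ for which $|s-b(s)|_\mu\leq3\delta$ and $D(\pi^s\|\pi)\leq3r$. Markov's inequality gives $\pi(T')\geq1/3$. By data processing,
\[
2P\geq D(\pi\|\pi_0)\geq\pi(T')\log\frac{|T|}{|T'|}-\log2,
\]
and the bound on $|T'|$ follows.
\end{proof}

A very small $r$ already gives a minoration with a logarithmic loss.

\begin{cor}
\label{logloss}
If $(\mu,T)$ is admissible, then there are $T'\subset T$ with $|T'|\geq e^{-7P}|T|$ and $c\in\conv\,T$ such that $|s-c|_\mu\leq C\ell$ for all $s\in T'$.
\end{cor}

\begin{proof}
Apply Proposition \ref{approx} with $r=p^{-6}$ and take $c=\bar\pi$. By Pinsker's inequality $|b-\bar\pi|_\mu\leq p^3\sqrt{6r}\leq3$ for $b\in K_{3r}(\pi)$.
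\end{proof}

To improve on this we apply Proposition \ref{approx} twice with $r=p/\ell^3$. The resulting set has so small a supremum, for a suitable new measure, that the loss in
Corollary \ref{logloss} becomes harmless.

\begin{proof}[Proof of Theorem \ref{main}]
By Remark \ref{symm} we may assume that $X$ is symmetric and that $p$ is large. By Lemma \ref{onedim} we may replace $p$ by $p/30$ and $A$ by $A/30$. So it suffices to treat the case
\[
p\geq p_0,\qquad P:=p\log\log p,\qquad e^{30P}\leq|T|<\infty .
\]
After passing to the linear span of the support of $X$ and projecting $T$ onto it, we may assume that $X$ has a density. Let $N(x):=\max_{t,s\in T}\langle t-s,x\rangle$, and rescale $T$ and $A$ so that
$\Ex N(X)=1/2$. We have to show that $A\leq C$.

\medskip
\noindent
{\bf Step 1.} \emph{Reduction to an admissible pair of small diameter.}

By Borell's lemma \cite{Bo}, $\Pr(N(X)>u)\leq2e^{-u/C}$ for $u>0$. Hence the intersection $K$ of $\{N\leq p^2\}$ with a sufficiently large Euclidean ball centered at $0$ satisfies
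$\Pr(X\notin K)\leq e^{-4p}$. Let $\mu$ be the law of $X$ conditioned on $K$. It is symmetric, and $(\mu,S)$ is admissible for every finite nonempty $S\subset\conv\,T$.

For distinct $t,s\in T$, Lemma \ref{onedim} shows that the half-space $\{\langle t-s,\cdot\rangle\geq A/2\}$ has $\mu$-measure at least $e^{-3p}-e^{-4p}\geq e^{-4p}$. Conditioning $\mu$ on it and using
\eqref{scale} we get
\begin{equation}
\label{sep2}
|t-s|_\mu\geq A/10\quad\mbox{for distinct }t,s\in T .
\end{equation}
By Corollary \ref{logloss} there is $T_1\subset T$ with $|T_1|\geq e^{-7P}|T|$ whose diameter in the seminorm $|\cdot|_\mu$ is at most $C\ell$.

\medskip
\noindent
{\bf Step 2.} \emph{Averages of averages.}

Put $r:=p/\ell^3$. By the choice of $P$, the error in Proposition \ref{approx} is at most a universal constant $C_1$. We may assume that $A/10>4C_1$.

Apply Proposition \ref{approx} to $(\mu,T_1)$. Denote by $\pi$, $\nu:=\nu_J$ and $B_J$ the corresponding objects from Lemma \ref{regular}. By \eqref{sep2} the map $b$ is injective; let
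$T_2\subset K_{3r}(\pi)$ be its image. Next apply Proposition \ref{approx} to $(\mu,T_2)$. We obtain a probability measure $\pi'$ on $T_2$ and, in the same way, a set $T_3\subset K_{3r}(\pi')$ such that
\begin{equation}
\label{T3}
|T_3|\geq e^{-21P}|T|,\qquad|t-s|_\mu\geq A/10-4C_1\quad\mbox{for distinct }t,s\in T_3 .
\end{equation}
We claim that
\begin{equation}
\label{small}
\int h_{T_3}(x-\bar\nu)\,\de\nu(x)\leq\frac1\ell .
\end{equation}
Each $u\in T_3$ is the barycenter of a measure $\pi'_u$ on $T_2$ with $D(\pi'_u\|\pi')\leq3r$. Let $V\sim\nu$, let $u(V)\in T_3$ maximize $\langle\cdot,V-\bar\nu\rangle$, and given $V$ draw $b$ from $\pi'_{u(V)}$.
Then $I(b;V)\leq3r$ by \eqref{chain}. Also $B_J(b)\leq3r\ell/P$, because $b\in K_{3r}(\pi)$. By Lemma \ref{regular} iii) the left-hand side of \eqref{small} equals
\[
\Ex\langle b,V-\bar\nu\rangle\leq3r\beta_J+\frac{3r\ell}P\leq\frac{15}{\ell^2}\leq\frac1\ell .
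\]

\medskip
\noindent
{\bf Step 3.} \emph{The measure $\nu$ still detects the separation.} We show that
\begin{equation}
\label{survive}
K_p(\mu)\subset K_{C_2p}(\nu).
\end{equation}
Let $D(\nu'\|\mu)\leq p$ and $g(x):=h_{T_1}(x)-\langle\bar\pi,x\rangle$. Lemma \ref{regular} ii) gives
\[
D(\nu'\|\nu)\leq p+\frac1{\beta_J}\int g\,\de\nu'=p+\frac p{4\ell}\int g\,\de\nu' .
\]
For $V\sim\nu'$ let $\sigma$ be the law of a maximizer of $\langle\cdot,V\rangle$ over $T_1-\bar\pi$. Lemma \ref{zhang} with $\nu_0=\mu$ and $h=Q=p$ yields
\[
\int g\,\de\nu'\leq W(\sigma,\nu')+\langle\bar\sigma,\bar\nu'\rangle\leq12+\sup\{\Ex\langle u,V\rangle\colon\ u\sim\sigma,\ I(u;V)\leq p\}.
\]
Here $|u|_\mu\leq C\ell$ by Step 1. By \eqref{chain}, the law of $V$ given $u$ has entropy at most $2p$ relative to $\mu$ on average. So \eqref{scale} bounds the supremum by $C\ell$, and \eqref{survive} follows.

\medskip
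\noindent
{\bf Step 4.} \emph{Conclusion.}

The numbers $\langle s,\bar\nu\rangle$, $s\in T_3$, lie in an interval of length $N(\bar\nu)\leq p^2$. Choose $T_4\subset T_3$ with $|T_4|\geq e^{-P}|T_3|$ on which they differ by at most $1$.
By \eqref{small} and the inequality $2\ell p^2\leq p^3$, the centered translate of $\nu$ and the set $\ell T_4$ form an admissible pair. Corollary \ref{logloss} gives $T_5\subset T_4$ and $c\in\conv\,T_4$ such that
\[
|T_5|\geq e^{-29P}|T|\geq2\qquad\mbox{and}\qquad|s-c|_\nu\leq C\quad\mbox{for }s\in T_5 .
\]
For $s\in T_5$ and $z\in K_p(\mu)$ we get from \eqref{survive} and \eqref{scale}
\[
\langle s-c,z\rangle=\langle s-c,z-\bar\nu\rangle+\langle s-c,\bar\nu\rangle\leq(1+C_2)|s-c|_\nu+1\leq C .
\]
Thus $|s-c|_\mu\leq C$ on $T_5$. As $T_5$ has two distinct points, \eqref{T3} gives $A\leq C$.
\end{proof}

\begin{rem}
\label{loss}
The last application of Lemma \ref{jump} in Section 4 has to bring the information down to a negative power of $p$, which takes about $\log p$ halvings. This produces the factor $\ell^3$ in
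Proposition \ref{tame} and forces $r\leq p/\ell^3$. Reaching such $r$ takes about $\log\log p$ steps in Lemma \ref{descent}, and each of them costs a multiple of $p/P$.
This is why we need $P=p\log\log p$.
\end{rem}

\section{Applications}

We start with a form of Theorem \ref{main} that covers sets of any size.

\begin{cor}
\label{anysize}
Let $X$ be log-concave and $p,q\geq1$. If $T$ satisfies \eqref{sep} and $|T|\geq e^q$, then
\[
\Ex\sup_{t,s\in T}\langle t-s,X\rangle\geq\frac AC\min\Big\{1,\frac q{pL(q)}\Big\}.
\]
\end{cor}

\begin{proof}
Assume that $X$ is symmetric and put $p':=\min\{p,q/L(q)\}$. If $p'<2$, the bound $A/(Cp)$ from Remark \ref{symm} suffices. Otherwise $p'L(p')\leq q$, and by Lemma \ref{onedim} the set $T$ is
$(p'A/p)$-separated in $L_{p'}$. Apply Theorem \ref{main} with $p'$ in place of $p$.
\end{proof}

\begin{cor}
\label{smp}
Every log-concave vector in $\er^d$ satisfies $\mathrm{SMP}_p(\kappa)$ with $\kappa=1/(CL(\min\{p,d\}))$. In particular it satisfies $\mathrm{SMP}(1/(CL(d)))$.
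\end{cor}

\begin{proof}
For $p\leq d$ take $q=p$ in Corollary \ref{anysize}. For symmetric log-concave vectors $\mathrm{SMP}_d(\kappa)$ implies $\mathrm{SMP}_p(\kappa/8)$ for all $p\geq d$, by \cite[Lemma 2.6]{La}.
Remark \ref{symm} removes the symmetry assumption.
\end{proof}

Through chaining, a minoration turns domination of weak moments into domination of strong moments.

\begin{cor}
Let $X$ be a log-concave vector in $\er^d$, and let $Y$ be any random vector such that $\|\langle t,Y\rangle\|_q\leq\|\langle t,X\rangle\|_q$ for all $q\geq1$ and $t\in\er^d$.
Then for every norm $\|\cdot\|$ on $\er^d$ and $1\leq p\leq d$,
\[
(\Ex\|Y\|^p)^{1/p}\leq C\Big(L(d)\log\Big(\frac{ed}p\Big)\Ex\|X\|+\sup_{\|t\|_*\leq1}\|\langle t,Y\rangle\|_p\Big).
\]
\end{cor}

\begin{proof}
By \cite[Proposition 6.3]{La} this inequality holds, with $1/\kappa$ in place of $L(d)$, for every $X$ that satisfies $\mathrm{SMP}(\kappa)$. Apply Corollary \ref{smp}.
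\end{proof}

\end{document}
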